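\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\VV}{\mathcal V}
\newcommand{\Os}{O^{\ast}}
\newcommand{\tr}{^{\mathsf T}}
\newcommand{\wn}[2]{\langle #1,#2\rangle}

\title[Integer Toeplitz and Hankel determinants]
{Short Pad\'e approximants and integer Toeplitz/Hankel determinants in subquadratic time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The determinant of an $n\times n$ Toeplitz or Hankel matrix with small integer entries has $n^{1+o(1)}$ bits at most, but the classical algorithms spend $n^{2+o(1)}$ bit operations on it.
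In this paper, we give a randomized algorithm which uses $O(n^{9/5+\varepsilon})$ bit operations.
It applies to every input and needs no genericity assumption.
The main step is the construction of two independent Pad\'e approximants with small integer coefficients.
The same method gives any single entry of the exact solution of a Toeplitz or Hankel system within this bound.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

In 1980, Brent, Gustavson and Yun \cite{BGY} showed that a Toeplitz or Hankel system of order $n$ over a field can be solved with $n^{1+o(1)}$ operations.
The determinant is obtained at the same cost.
For a matrix whose entries are integers of $b$ bits, running such an algorithm modulo many primes takes
\begin{equation}\label{eq:classical}
(bn^2)^{1+o(1)}
\end{equation}
bit operations (see \cite{GG,Pan} for these techniques).
This is essentially optimal for the full solution of a linear system, which can have about $bn^2$ bits.
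The determinant has only about $bn$ bits, so one may ask whether the exponent $2$ can be lowered for it.
To our knowledge, this problem has been open.
In this paper, we answer it affirmatively.

For matrices with polynomial entries, the corresponding barrier was broken by Villard \cite{Villard} in his work on generic bivariate resultants.
He computes a small corner of the inverse matrix to low precision, writes it as a matrix fraction, and takes the determinant of the denominator.
Further results in this direction are given in \cite{KPSV,PSV}, and \cite{HL21} treats generic resultants over finite fields by another method.
Villard's approach uses genericity twice: the denominator has to be balanced, and it has to account for the whole determinant.
Both properties can fail for special matrices.
We keep the idea of a small projection of the inverse, but work over $\Z$ and assume neither property.

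In \S2, we recall the relation between Hankel matrices and Pad\'e approximants, and list the known algorithms that we use.

In \S3, we relax the Pad\'e conditions by about $m\approx n^{1/5}$ degrees.
There are then two independent approximants whose coefficients are integers of about $bn/m$ bits, instead of $bn$ bits.
Theorem \ref{thm:short} states that such a pair can be found by reducing $O(\log n)$ lattices of rank $O(m)$.

In \S4, we use this pair to replace a Hankel system of order $n$ with a linear system of order $O(m)$.
For a nonsingular Toeplitz or Hankel matrix $M$ and vectors $u,v$, all with entries of $b\le n$ bits, this gives the rational number $u\tr M^{-1}v$ in $O(bn^{9/5+\varepsilon})$ bit operations (Corollary \ref{cor:entry}).

In \S5, we compute the largest invariant factors of $M$ from a random projection of $M^{-1}$, and the product of the others by elimination with a small modulus.
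Our main result, Theorem \ref{thm:main}, is that the determinant of every integer Toeplitz or Hankel matrix can be computed by a randomized algorithm in
\begin{equation}\label{eq:main}
O\big(b^2n^{9/5+\varepsilon}\big)
\end{equation}
bit operations.

\S6 contains some questions left open.
The proofs of Theorem \ref{thm:short} and of two auxiliary propositions are given in the appendices.

\subsection*{Notation}
We count bit operations on a random access machine.
We say that a \emph{randomized algorithm} computes a quantity if it always stops within the stated time and its answer is correct with probability $1-o(1)$ as $n\to\infty$, uniformly in the input.
A cost is $\Os(T)$ if it can be made $O(n^{\varepsilon}T)$ for every fixed $\varepsilon>0$, the algorithm being allowed to depend on $\varepsilon$.

Let $S$ be a commutative ring.
For $f\in S((x^{-1}))$, we denote by $\deg f$ the largest exponent occurring in $f$, with $\deg 0=-\infty$, and by $[f]_+$ the polynomial part of $f$.
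A column vector $(y_0,\ldots,y_{n-1})\tr$ of unknowns is identified with the polynomial $\sum y_ix^i$.
For a finite sequence $v=(v_0,v_1,\ldots)$, we put $\widehat v=\sum v_ix^{-i-1}$.
For a real vector or polynomial $f$, we write $|f|$ for the largest absolute value of its coefficients.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hankel matrices and Pad\'e approximants}

In this section, we fix our algebraic setting and collect the results that we quote.
Reversing the columns turns a Toeplitz matrix into a Hankel matrix, so we only consider the latter.

\subsection{Fundamental pairs}
Let $a_0,\ldots,a_{2n-2}\in S$ and put $a_i=0$ for $i\ge 2n-1$.
We write
\[ M_r=(a_{i+j})_{0\le i,j<r},\qquad M=M_n,\qquad A=\sum_{i\ge0}a_ix^{-i-1}.\]
Let $\mu:S[x]\to S$ be the linear form with $\mu(x^i)=a_i$.
For $Q\in S[x]$, we have
\[ QA=P_Q+R_Q,\qquad P_Q=[QA]_+,\qquad R_Q=\sum_{i\ge0}\mu(x^iQ)\,x^{-i-1}.\]
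Thus, for $\deg y<r$ and $v\in S^r$, the equation $M_ry=v$ means that $\deg(R_y-\widehat v)<-r$.

The polynomial
\begin{equation}\label{eq:wronskian}
\wn{Q}{Q'}=Q'P_Q-QP_{Q'}=QR_{Q'}-Q'R_Q
\end{equation}
is $S$-bilinear and alternating in $Q$ and $Q'$.
Cramer's rule gives
\begin{equation}\label{eq:cramer}
\wn{Q}{Q'}\,y=\wn{y}{Q'}\,Q+\wn{Q}{y}\,Q'\qquad (y\in S[x]).
\end{equation}

\begin{definition}
Suppose that $1\le r\le n$ and that $M_r$ is invertible over $S$.
The \emph{fundamental pair of order $r$} is the unique pair $(F,G)$ of polynomials such that $F$ is monic of degree $r$, $\deg G<r$, and
\[ \deg R_F<-r,\qquad \deg (R_G-x^{-r})<-r.\]
\end{definition}

Both $F-x^r$ and $G$ are solutions of linear systems with matrix $M_r$.
They determine the solutions of all the others, by the following classical formula (see \cite{HR}).

\begin{lemma}\label{lem:inversion}
We have $\wn{F}{G}=1$, and the solution of $M_ry=v$ is
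\[ y=[F\widehat v]_+\,G-[G\widehat v]_+\,F.\]
\end{lemma}

\begin{proof}
Take polynomial parts in the last expression of \eqref{eq:wronskian}.
The degree conditions give $\wn{F}{G}=1$, $\wn{F}{y}=[F\widehat v]_+$ and $\wn{y}{G}=-[G\widehat v]_+$.
Now apply \eqref{eq:cramer}.
\end{proof}

\begin{corollary}\label{cor:newton}
Let $S=\Z/\sigma\Z$ with $\log\sigma\le n^{O(1)}$, and let $M_r$ be invertible over $S$.
From a pair in $S[x]$ which agrees with $(F,G)$ modulo every prime factor of $\sigma$, one can compute $(F,G)$ in $\Os(r\log\sigma)$ bit operations.
\end{corollary}

\begin{proof}
Suppose that our pair is correct modulo an ideal $I$.
The formula of Lemma \ref{lem:inversion}, truncated to degree less than $r$, then defines an operator $\Psi\equiv M_r^{-1}\bmod I$.
If $y$ solves $M_ry=v$ modulo $I$, then $y-\Psi(M_ry-v)$ solves it modulo $I^2$.
So $O(1)$ polynomial multiplications make the pair correct modulo $I^2$.
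We start with the nilradical, whose $e$-th power is zero for $e\ge\log_2\sigma$.
\end{proof}

\subsection{Known algorithms}
We freely use the softly linear algorithms for multiplication, division, gcd, continued fractions, rational reconstruction, simultaneous reduction, and univariate evaluation and interpolation \cite{GG}.
We also need the following four results.

\begin{theorem}\label{thm:tools}
Let $\varepsilon>0$.
\begin{enumerate}
\item[(i)] \textup{(\cite{BGY}, \cite[Chapter 11]{GG})}
For a Hankel matrix $M$ of order $d$ over a field, the fast Euclidean algorithm computes $\det M$, the largest $r\in\{0,\ldots,d\}$ with $\det M_r\ne0$, and, if $r>0$, the fundamental pair of order $r$.
It is the same algorithm for all fields, and uses $O(d^{1+\varepsilon})$ ring operations, zero tests and inversions.
Here $\det M_0=1$.
\item[(ii)] \textup{(\cite{NSV})}
Given a basis of a lattice of rank $d$ in $\Z^d$ with entries of $\beta$ bits, one can compute in $O\big((d^5\beta)^{1+\varepsilon}\big)$ bit operations a basis $b_1,\ldots,b_d$ whose Gram--Schmidt vectors $b_j^*$ satisfy
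\[ \|b_i\|_2\le C^d\,\|b_j^*\|_2\qquad (i\le j),\]
where $C$ is an absolute constant.
\item[(iii)] \textup{(\cite[\S4]{KU})}
Let $\nu$ be fixed and $d$ be large.
A polynomial over $\Z/\rho\Z$ in $\nu$ variables, of degree less than $d$ in each, can be evaluated at $t$ given points in $O\big(((d^\nu+t)\log\rho)^{1+\varepsilon}\big)$ bit operations.
\item[(iv)] \textup{(\cite{Storjohann})}
The Smith normal form of a $d\times d$ integer matrix with entries of $\beta$ bits can be computed in $O\big((d^4\beta)^{1+\varepsilon}\big)$ bit operations.
\end{enumerate}
\end{theorem}

\subsection{Parameters}
From now on, the $a_i$ are integers with $|a_i|<2^b$.
We assume that $n$ is large and that $\log_2n\le b\le n$.
Let $m$ be the power of $2$ with $n^{1/5}\le m<2n^{1/5}$, and set
\[ L=2nb,\qquad K=\lceil L/m\rceil,\qquad X=2^{3K}.\]
By Hadamard's inequality, every minor of $M$ is at most $2^L$ in absolute value.
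We have
\begin{equation}\label{eq:budget}
m^4L\le m^5K=O(nK),\qquad nK=O(bn^{9/5}).
\end{equation}
Since $K>bn^{4/5}$, every quantity of size $2^{O(m+b)}$ is $X^{o(1)}$.

By a \emph{random prime} we mean a uniformly chosen prime in $[n^3,2n^3]$.
It divides a given nonzero integer of $O(L)$ bits with probability $o(1)$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Short approximants}

In this section and the next, we suppose that $\det M\neq0$.
Let $(F,G)$ be the fundamental pair of order $n$ over $\Q$.
It can have about $nL$ bits, which is too many to write down.
We introduce a substitute with about $nK$ bits.

\subsection{Approximants with slack}

\begin{definition}
For $1\le r\le n$, the space of \emph{approximants with slack $r$} is
\[ \VV_r=\{Q\in\Q[x]\mid \deg Q<n+r,\ \deg R_Q<r-n\}.\]
\end{definition}

The second condition says that $\mu(x^iQ)=0$ for $0\le i<n-r$.
Note that $F,G\in\VV_1$.

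\begin{lemma}\label{lem:slack}
The following statements hold.
\begin{enumerate}
\item[(i)] Let $Q\in\VV_r$ and $\gamma\in\Q[x]$ with $\deg\gamma\le j\le n-r$.
Then $\gamma Q\in\VV_{r+j}$, and $\wn{\gamma Q}{Q'}=\gamma\wn{Q}{Q'}$ for all $Q'$.
\item[(ii)] If $Q,Q'\in\VV_r$, then $\deg\wn{Q}{Q'}\le 2r-2$.
\item[(iii)] The map $(\alpha,\beta)\mapsto\alpha F+\beta G$ is a bijection from the pairs of polynomials of degree less than $m$ onto $\VV_m$.
Its inverse is $Q\mapsto(\wn{Q}{G},\wn{F}{Q})$, and
\[ \wn{\alpha F+\beta G}{\alpha'F+\beta'G}=\alpha\beta'-\alpha'\beta.\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), we have $\deg\gamma R_Q<0$, and so $R_{\gamma Q}=\gamma R_Q$.
Both claims follow.
Statement (ii) is read off from \eqref{eq:wronskian}.
The same formula shows that $\wn{Q}{G}$ and $\wn{F}{Q}$ have degree less than $m$ for $Q\in\VV_m$.
Hence (iii) follows from (i), \eqref{eq:cramer} and $\wn{F}{G}=1$.
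\end{proof}

\subsection{Existence and construction}

\begin{proposition}\label{prop:existence}
There exist $Q,Q'\in\VV_m\cap\Z[x]$ such that $|Q|,|Q'|\le 2m\cdot2^K$ and $\wn{Q}{Q'}\ne0$.
\end{proposition}

\begin{proof}
The lattice $\VV_m\cap\Z[x]$ is the kernel of the $(n-m)\times(n+m)$ matrix $(a_{i+j})$.
The rows are independent, since $\det M\ne0$.
So the lattice has rank $2m$, and its covolume is at most the product of the lengths of the rows, which is at most $2^L$.
By Minkowski's second theorem, its successive minima satisfy $\lambda_1\cdots\lambda_{2m}\le(2m)^m2^L$.
As $\lambda_1\ge1$, we get $\lambda_{m+1}\le2m\cdot2^K$.

It remains to show that $\wn{\cdot}{\cdot}$ cannot vanish identically on a subspace of $\VV_m$ of dimension $m+1$.
By Lemma \ref{lem:slack} (iii), the pairs $(\alpha,\beta)$ in such a subspace would be polynomial multiples of a single coprime pair.
The multipliers have degree less than $m$, so the dimension would be at most $m$.
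\end{proof}

The central step of our algorithm is a constructive version of this proposition.

\begin{theorem}\label{thm:short}
There is a randomized algorithm which computes, in $\Os(nK)$ bit operations, polynomials $Q,Q'\in\VV_{3m}\cap\Z[x]$ with coefficients of $O(K\log n)$ bits such that $\wn{Q}{Q'}\ne0$.
\end{theorem}

We prove Theorem \ref{thm:short} in Appendix \ref{app:short}.

\begin{remark}
Proposition \ref{prop:existence} is an instance of Siegel's lemma, as it is used in Diophantine approximation (cf.~\cite{BV}).
The difficulty in Theorem \ref{thm:short} is that we cannot afford to write down a basis of the lattice.
We can only reduce a projection of it to $O(m)$ coordinates, known modulo an integer $N$, and a short vector of the projection need not come from a short approximant.
We show that, for a random projection, it becomes short after multiplication by some polynomial of small degree and height.
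Repeating the procedure halves the degree of this unknown multiplier each time.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From short approximants to the inverse}

In this section, we compute an $m\times m$ projection of $M^{-1}$ exactly.
For sequences $u,v$ of $n+m-1$ integers, we consider the $n\times m$ matrices
\begin{equation}\label{eq:UV}
U=(u_{i+j}),\qquad V=(v_{i+j})\qquad(0\le i<n,\ 0\le j<m).
\end{equation}

\subsection{A linear system of order $O(m)$}
Let $Q,Q'$ be as in Theorem \ref{thm:short}.
We abbreviate $P_Q,R_Q,P_{Q'},R_{Q'}$ to $P,R,P',R'$, and put
\[ c=\wn{Q}{Q'},\qquad \tau=[Q\widehat v]_+,\qquad \tau'=[Q'\widehat v]_+.\]
Then $c\in\Z[x]$ is nonzero and has degree less than $6m$.
For $0\le j<m$ and unknown polynomials $e,e'$ of degree less than $3m$, set
\[ T=x^j\tau+e,\quad T'=x^j\tau'+e',\quad Y=TQ'-T'Q,\quad Z=TP'-T'P.\]
We impose the conditions
\begin{gather}
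c\mid Y,\qquad c\mid Z,\label{eq:div}\\
\deg Y<\deg c+n,\qquad \deg\big(TR'-T'R-cx^j\widehat v\big)<\deg c-n.\label{eq:deg}
\end{gather}

\begin{lemma}\label{lem:system}
Let $S$ be a commutative ring in which $\det M$ and the leading coefficient of $c$ are units.
Then \eqref{eq:div} and \eqref{eq:deg} have a common solution $(e,e')$ over $S$.
For every such solution, $Y/c$ is column $j$ of $M^{-1}V$.
\end{lemma}

\begin{proof}
A polynomial $y$ of degree less than $n$ is column $j$ of $M^{-1}V$ if and only if
\begin{equation}\label{eq:column}
\deg\big(yA-z-x^j\widehat v\big)<-n
\end{equation}
for some polynomial $z$.
Given a solution $(e,e')$, put $y=Y/c$ and $z=Z/c$.
Since $YA-Z=TR'-T'R$, the conditions \eqref{eq:deg} say exactly that $\deg y<n$ and that \eqref{eq:column} holds.

For the existence, start from $y$ and $z$ satisfying \eqref{eq:column} with $\deg y<n$.
Define the polynomials $T=yP-zQ$ and $T'=yP'-zQ'$.
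We have
\[ T-x^j\tau=Q\big(yA-z-x^j\widehat v\big)-yR+x^j\big(Q\widehat v-\tau\big),\]
and each of the three terms has degree less than $3m$.
The same applies to $T'-x^j\tau'$.
Finally, \eqref{eq:wronskian} gives $Y=cy$ and $Z=cz$, so that \eqref{eq:div} and \eqref{eq:deg} hold.
\end{proof}

\subsection{Coefficients of a quotient}
The system has to be set up with a precision of $O(L)$ bits.
Ordinary division by $c$ at this precision would cost about $nL$.
However, only a few coefficients of each quotient are needed.

\begin{proposition}\label{prop:window}
Let $f,c\in\Z[x]$ have degrees $O(n)$ and $O(m)$, respectively, and coefficients of $O(K\log n)$ bits.
Let $N'$ be an integer of $O(L)$ bits which is prime to the leading coefficient of $c\neq0$.
For $0\le i=O(n)$ and $t=O(m)$, the coefficients of $x^{i-1},\ldots,x^{i-t}$ in $f/c\in(\Z/N'\Z)((x^{-1}))$ can be computed in $\Os(nK)$ bit operations.
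\end{proposition}

The proof is given in Appendix \ref{app:aux}.

\subsection{Exact projections}

\begin{theorem}\label{thm:projection}
If the entries of $u$ and $v$ have $O(b)$ bits, then a randomized algorithm computes $U\tr M^{-1}V\in\Q^{m\times m}$ in $\Os(nK)$ bit operations.
\end{theorem}

\begin{proof}
Compute $Q$ and $Q'$ by Theorem \ref{thm:short}.
With $O(1)$ multiplications, each costing $\Os(nK)$, we obtain $P,P',R,R',c,\tau,\tau'$ and
\[ Y_0=\tau Q'-\tau'Q,\qquad Z_0=\tau P'-\tau'P,\qquad \tau R'-\tau'R-c\widehat v.\]
By Cramer's rule, the entries of $U\tr M^{-1}V$ have numerators and denominators of $O(L)$ bits.
Choose a power $N'$ of a new random prime, with $O(L)$ bits and large enough for their rational reconstruction.
With probability $1-o(1)$, Lemma \ref{lem:system} applies to $S=\Z/N'\Z$.

Condition \eqref{eq:div} means that the coefficients of $x^{-1},\ldots,x^{-\deg c}$ vanish in
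\[ \frac Yc=x^j\frac{Y_0}c+e\frac{Q'}c-e'\frac Qc\qquad\mbox{and}\qquad \frac Zc=x^j\frac{Z_0}c+e\frac{P'}c-e'\frac Pc.\]
Six applications of Proposition \ref{prop:window} give these $O(m)$ equations for all $j$ at once.
Next, we have $\deg(eQ'-e'Q)<n+6m$ and $\deg(eR'-e'R)<6m-n$.
So only $O(m)$ of the equations in \eqref{eq:deg} involve the unknowns, and their coefficients have already been computed.
The others hold automatically, because the system has a solution.

We thus have $O(m)$ equations in $6m$ unknowns, with $m$ right-hand sides and a matrix independent of $j$.
As $N'$ is a prime power, row and column operations with pivots of minimal valuation make the matrix diagonal.
This gives a solution for each $j$ in $O(m^3)$ operations on numbers of $O(L)$ bits.

Let $g=x^{n+m}\widehat u\in\Z[x]$.
The $(i,j)$ entry of $U\tr M^{-1}V$ is the coefficient of $x^{n+m-1-i}$ in $gY/c$.
All entries modulo $N'$ are therefore found by applying Proposition \ref{prop:window} to $gY_0$, $gQ$ and $gQ'$, followed by $O(m^3)$ operations in $S$.
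We finish with $m^2$ rational reconstructions.
By \eqref{eq:budget}, the total cost is $\Os(nK)$.
\end{proof}

Padding two vectors with zeros and taking the upper left entry, we obtain the following.

\begin{corollary}\label{cor:entry}
For $u,v\in\Z^n$ with entries of $O(b)$ bits, a randomized algorithm computes $u\tr M^{-1}v$ in $\Os(bn^{9/5})$ bit operations.
\end{corollary}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From the inverse to the determinant}

In this section, we prove \eqref{eq:main}.
For nonsingular $M$, we write
\[ \Gamma=\Z^n/M\Z^n\cong\bigoplus_{i=1}^n\Z/s_i\Z,\qquad s_{i+1}\mid s_i,\]
so that $|\det M|=s_1\cdots s_n$.
Put $\kappa=m/4$.

\subsection{Large invariant factors}
Let $B_0$ be the power of $2$ with $n^4\le B_0<2n^4$.
We choose the entries of $u$ and $v$ in \eqref{eq:UV} independently and uniformly from $\{0,\ldots,B_0-1\}$.

\begin{lemma}\label{lem:random}
Let $p$ be a prime and $W\subset\F_p^n$ a subspace of dimension at most $\kappa$.
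The probability that $\varphi\tr V\equiv0\bmod p$ for some nonzero $\varphi\in W$ is at most $\max(2^{-m/12},\kappa/B_0)$.
\end{lemma}

\begin{proof}
Let $i$ be the last index with $\varphi_i\ne0$.
The $j$-th equation of $\varphi\tr V\equiv0$ determines $v_{i+j}\bmod p$ from the preceding entries of $v$.
So for a fixed $\varphi$ the probability is at most $\pi_p^m$, where $\pi_p$ is the largest probability of a residue class.

Suppose that $p\le B_0$.
Then $\pi_2=1/2$, and $\pi_p\le2/p$ for odd $p$.
In both cases $\pi_p\le p^{-1/3}$, and summing over $\varphi$ gives the bound $p^{m/4-m/3}\le2^{-m/12}$.

Suppose that $p>B_0$.
The same count, for $v$ uniform modulo $p$, shows that $\varphi\mapsto\varphi\tr V$ is injective on $W$ for some $v$.
Hence one of the maximal minors of this map is a nonzero polynomial over $\F_p$ in the entries of $v$, of degree at most $\kappa$.
By the Schwartz--Zippel lemma, it vanishes with probability at most $\kappa/B_0$.
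\end{proof}

\begin{proposition}\label{prop:large}
A randomized algorithm computes $s_1,\ldots,s_\kappa$ in $\Os(nK)$ bit operations.
\end{proposition}

\begin{proof}
Let $\Gamma_V\subset\Gamma$ be generated by the columns of $V$.
Let $\Gamma_{U,V}$ be its image under
\[ \psi:\Gamma\longrightarrow(\Q/\Z)^m,\qquad z\longmapsto U\tr M^{-1}z.\]
We claim that, with probability $1-o(1)$, the $\kappa$ largest invariant factors of $\Gamma_{U,V}$ are $s_1,\ldots,s_\kappa$.

Fix a surjection of $\Gamma$ onto $\Gamma_1=\bigoplus_{i\le\kappa}\Z/s_i\Z$.
If $\Gamma_V$ does not map onto $\Gamma_1$, then for some prime $p\mid\det M$ a nonzero linear form $\Z^n\to\Gamma_1\to\F_p$ kills the columns of $V$.
There are at most $L\le2n^2$ such primes.
By Lemma \ref{lem:random}, this has probability $o(1)$.

So we may assume that $\Gamma_V$ has a quotient, and hence also a subgroup $\Gamma'$, isomorphic to $\Gamma_1$.
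We choose $\Gamma'$ independently of $U$.
The map $z\mapsto pM^{-1}z\bmod p$ embeds the $p$-torsion of $\Gamma'$ in $\F_p^n$, as a subspace of dimension at most $\kappa$.
Lemma \ref{lem:random} for $U$ now shows that $\psi$ is injective on $\Gamma'$ with probability $1-o(1)$.
Then $\Gamma_{U,V}$ is a subquotient of $\Gamma$ containing a copy of $\Gamma_1$, which proves the claim.

Compute $U\tr M^{-1}V$ by Theorem \ref{thm:projection}, and its least common denominator $E$, which divides $\det M$.
Let $d_1,\ldots,d_m$ be the diagonal of the Smith form of $E\,U\tr M^{-1}V$.
Then $\Gamma_{U,V}$ has the invariant factors $E/\gcd(E,d_i)$.
By Theorem \ref{thm:tools} (iv), this last step costs $\Os(m^4L)$.
\end{proof}

\subsection{Small invariant factors}
For a square matrix $M'$ over $\Z/\sigma\Z$, let $D(M',\sigma)$ be the order of its cokernel.
Thus $D(M,\sigma)=\prod_i\gcd(s_i,\sigma)$.

\begin{proposition}\label{prop:small}
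If $\det M\ne0$ and $2\le\sigma\le2^L$, then $D(M,\sigma)$ can be computed deterministically in $\Os(L\log\sigma)$ bit operations.
\end{proposition}

The proof does not need the factorization of $\sigma$.
It is given in Appendix \ref{app:aux}.

\subsection{Main theorem}

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$, there is a randomized algorithm which computes the determinant of any $n\times n$ Toeplitz or Hankel matrix with integer entries of absolute value less than $2^b$ \textup{(}$b\ge1$\textup{)} in $O(b^2n^{9/5+\varepsilon})$ bit operations.
\end{theorem}

\begin{proof}
If $b>n$, the bound \eqref{eq:classical} suffices.
If $b<\log_2n$, we replace $b$ with $\lceil\log_2n\rceil$.
So we may work under the assumptions of \S2.

Compute $\det M$ modulo a random prime $\ell$ by Theorem \ref{thm:tools} (i).
If the result is $0$, we answer $0$, which is wrong with probability $o(1)$.
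Otherwise $M$ is nonsingular, and Proposition \ref{prop:large} gives $s_1,\ldots,s_\kappa$.
Put $\sigma=s_\kappa$.
Then
\[ |\det M|=D(M,\sigma)\prod_{i=1}^{\kappa}\frac{s_i}{\sigma},\]
where $D(M,1)=1$.
Since $\sigma^\kappa\le|\det M|\le2^L$, we have $\log_2\sigma\le4K$.
Hence Proposition \ref{prop:small} gives $D(M,\sigma)$ in $\Os(LK)=\Os(b^2n^{9/5})$ bit operations.
The sign is determined by the nonzero residue $\det M\bmod\ell$.
\end{proof}

\begin{remark}
For dense matrices, the use of denominators of random linear systems to find a large divisor of the determinant appears in \cite{ABM}.
The separate treatment of large and small invariant factors is used in \cite{EGV}.
Random Toeplitz multipliers as in Lemma \ref{lem:random} go back to Kaltofen and Saunders \cite{KS}.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Discussions on the bound}

The exponent $9/5$ balances the size $bn^2/m$ of a short approximant against the cost $bnm^4$ of lattice reduction.
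We have no reason to expect that it is optimal, and we do not know whether $n^{1+o(1)}$ bit operations suffice for general Toeplitz matrices with small entries.

The factor $b^2$ comes from Proposition \ref{prop:small} alone, all the other steps being linear in $b$.
Because of it, \eqref{eq:main} improves on \eqref{eq:classical} only for $b\le n^{\theta}$ with a fixed $\theta<1/5$.
Also, our algorithm is of Monte Carlo type.
It would be interesting to certify its answer, or to remove the randomness, in subquadratic time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\appendix
\section{Proof of Theorem \ref{thm:short}}\label{app:short}

In this appendix, $\T=\R/\Z$, and $\T[x]$ denotes the $\Z[x]$-module of polynomials with coefficients in $\T$.
For a vector or polynomial $w$ over $\T$, we write $\|w\|$ for the largest distance from a coefficient to $0$.
We put $\mathbf e(t)=e^{2\pi it}$.
The letter $\delta$ always denotes a negative integral power of $X$.

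\subsection{A random test}

\begin{definition}
A polynomial $w\in\T[x]$ is \emph{$(k,\delta)$-good} if there is a nonzero $\gamma\in\Z[x]$ such that $\deg\gamma<k$, $|\gamma|<X$ and $\|\gamma w\|\le\delta$.
\end{definition}

Let $1\le k\le m$ and $B=X^2/\delta$.
Choose eight vectors $z^{(1)},\ldots,z^{(8)}$ independently and uniformly from $\{0,\ldots,B-1\}^{3n}$.
For $w=\sum_i\theta_ix^i\in\T[x]$ of degree less than $2n$, define
\[ \Theta(w)=\Big(\sum_i\theta_i\,z^{(t)}_{i+j}\Big)_{0\le j<k,\ 1\le t\le8}\in\T^{8k}.\]

\begin{lemma}\label{lem:test}
If $w$ is not $(k,\delta)$-good, then $\|\Theta(w)\|\le1/(2X)$ holds with probability at most $4^8(3/X)^{8k}$.
\end{lemma}

\begin{proof}
Consider a single vector $z$, and let $y_j(z)=\sum_i\theta_iz_{i+j}$.
It suffices to show that the event
\[ \mathcal E(z):\quad\|y_j(z)\|\le\frac1{2X}\quad(0\le j<k)\]
has probability at most $4(3/X)^k$.

We first smooth the distribution of $z$.
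Put $B_1=X/\delta$.
Let $z'$ have $3n$ independent coordinates, each of which is a sum of $k+1$ independent terms: one uniform in $\{-kB_1,\ldots,B-1\}$, and $k$ uniform in $\{0,\ldots,B_1-1\}$.
Such a coordinate takes each value in $\{0,\ldots,B-1\}$ with probability exactly $1/(B+kB_1)$.
Therefore
\[ \Pr\mathcal E(z)\le(1+k/X)^{3n}\Pr\mathcal E(z')\le2\Pr\mathcal E(z').\]

The function
\[ \Big|\frac1X\sum_{a=0}^{X-1}\mathbf e(at)\Big|^2=\sum_{|a|<X}\frac{X-|a|}{X^2}\,\mathbf e(at)\]
is nonnegative, and is at least $4/\pi^2>1/3$ for $\|t\|\le1/(2X)$.
Take the product of its values at the $y_j(z')$ and expand it.
This gives
\[ \Pr\mathcal E(z')\le\Big(\frac3X\Big)^k\sum_{\gamma}\Big|\mathbb E\,\mathbf e\Big(\sum_i(\gamma w)_i\,z_i'\Big)\Big|,\]
where $\gamma\in\Z[x]$ runs over the polynomials with $\deg\gamma<k$ and $|\gamma|<X$.
There are fewer than $(2X)^k$ of them, and $\gamma=0$ contributes $1$.

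If $\gamma\ne0$, then some coefficient $\theta$ of $\gamma w$ has $\|\theta\|>\delta$, since $w$ is not good.
The mean of $\mathbf e(a\theta)$ over $0\le a<B_1$ has absolute value at most $1/(2B_1\delta)=1/(2X)$.
This mean occurs $k$ times as a factor of the expectation, so $\gamma$ contributes at most $(2X)^{-k}$.
The sum is thus at most $2$, as required.
\end{proof}

\subsection{The lattice step}
Let $N$ be a positive integer with $\log N=O(K\log n)$.
Let $w_0,\ldots,w_{2k-1}\in\T[x]$ have degree less than $2n$, be killed by $N$, and be independent of the random vectors $z^{(t)}$.
For $\xi\in\Z^{2k}$, we write $w_\xi=\sum_i\xi_iw_i$.

\begin{proposition}\label{prop:step}
From the vectors $\Theta(w_i)$, one can compute in $\Os(nK)$ bit operations a set $\Sigma\subset\Z^{2k}$ of at most $10k$ vectors, each with $|\xi|\le X^2$, which has the following properties.
\begin{enumerate}
\item[(i)] Every $\xi\in\Z^{2k}$ with $|\xi|<X$ and $\|w_\xi\|\le\delta X^{-6}$ lies in the $\Z$-span of $\Sigma$.
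\item[(ii)] With probability at least $1-1/X$, the polynomial $w_\xi$ is $(k,\delta)$-good for all $\xi\in\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the lattice
\[ \big\{(X^{-1}\xi,\,X^3y)\ \big|\ \xi\in\Z^{2k},\ y\in\R^{8k},\ y\equiv\Theta(w_\xi)\bmod\Z^{8k}\big\}\]
of rank $10k$.
It has an evident triangular basis.
After multiplication by $NX$, this basis is integral with entries of $O(K\log n)$ bits.
Apply Theorem \ref{thm:tools} (ii), at a cost of $\Os(m^5K)$, and undo the scaling.
Let $\Sigma$ consist of the $\xi$ belonging to the new basis vectors of length at most $X$.
Each of them satisfies $|\xi|\le X^2$ and $\|\Theta(w_\xi)\|\le X^{-2}$.

If $\xi$ is as in (i), then $\|\Theta(w_\xi)\|\le2nB\delta X^{-6}\le X^{-3}$.
So $\xi$ belongs to a lattice vector of length at most $\sqrt{10k}$.
Suppose that $\xi\neq0$, and let $b_j$ be the last basis vector occurring in this lattice vector.
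Then $\|b_j^*\|_2\le\sqrt{10k}$, and hence $\|b_i\|_2\le C^{10k}\sqrt{10k}\le X$ for all $i\le j$.
This proves (i).

For (ii), apply Lemma \ref{lem:test} to all $\xi$ with $|\xi|\le X^2$.
The probability of failure is at most $(3X^2)^{2k}\cdot4^8(3/X)^{8k}\le1/X$.
\end{proof}

\subsection{Construction of the approximants}
Write $m=2^h$, and put
\[ \delta_j=X^{-6(h-j)-3}\qquad(0\le j\le h).\]
Choose a random prime $\ell$.
We may assume that $\ell\nmid\det M$.
Let $N$ be the least power of $\ell$ with $N\ge X^{6h+10}$, so that $\log N=O(K\log n)$.
By Theorem \ref{thm:tools} (i) and Corollary \ref{cor:newton}, we compute $F$ and $G$ modulo $N$ in $\Os(nK)$ bit operations.

Let $\Z_{(\ell)}$ be the localization of $\Z$ at $\ell$.
For $f\in\Z_{(\ell)}[x]$, let $w(f)\in\T[x]$ be obtained by reducing $f$ modulo $N$ and then dividing by $N$.
For $f\ne0$, let $\operatorname{ct}(f)$ be the largest power of $\ell$ dividing $f$.
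By Gauss's lemma, $\operatorname{ct}$ is multiplicative.

\begin{proof}[Proof of Theorem \ref{thm:short}]
We proceed in four steps.

\emph{Step 1: two good elements.}
For $Q\in\VV_m$, let $\xi(Q)\in\Q^{2m}$ consist of the coefficients of $x^n,\ldots,x^{n+m-1}$ in $Q$ and the numbers $\mu(x^iQ)$ for $n-m\le i<n$.
Since $M$ is invertible over $\Z_{(\ell)}$, this defines an isomorphism
\[ \VV_m\cap\Z_{(\ell)}[x]\longrightarrow\Z_{(\ell)}^{2m}.\]
We denote its inverse by $\xi\mapsto Q_\xi$.
Apply Proposition \ref{prop:step} with $k=m$, $\delta=\delta_0$ and $w_\xi=w(Q_\xi)$.

Its input is obtained as follows.
By Lemma \ref{lem:slack} (iii), the polynomials $x^iF$ and $x^iG$ with $0\le i<m$ form a basis of $\VV_m\cap\Z_{(\ell)}[x]$.
The values of $\Theta\circ w$ on this basis are read off from the sixteen correlations of $F$ and $G$ with the $z^{(t)}$, each of which is one polynomial product modulo $N$.
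The values of $\xi$ on it are coefficients of $F,G,R_F,R_G$.
The change of basis then takes $O(m^3)$ operations modulo $N$.

Let $Q_1,Q_2$ be the polynomials of Proposition \ref{prop:existence}.
The vectors $\xi(Q_i)$ and the polynomial $\wn{Q_1}{Q_2}$ are integral, and
\[ |\xi(Q_i)|<X,\qquad \|w(Q_i)\|\le X/N\le\delta_0X^{-6},\qquad 0<|\wn{Q_1}{Q_2}|<X.\]
Here the last inequality holds because $|\wn{Q_1}{Q_2}|\le8n^22^b(2m\cdot2^K)^2$.
Thus $\xi(Q_1)$ and $\xi(Q_2)$ lie in the $\Z$-span of $\Sigma$.
By bilinearity, there are $\xi,\xi'\in\Sigma$ such that
\begin{equation}\label{eq:content}
\wn{Q_\xi}{Q_{\xi'}}\ne0\quad\mbox{and}\quad\operatorname{ct}\big(\wn{Q_\xi}{Q_{\xi'}}\big)<X.
\end{equation}
We find them by evaluating $\alpha\beta'-\alpha'\beta$ modulo $N$ for the $O(m^2)$ pairs from $\Sigma$.
We then compute $Q_\xi$ and $Q_{\xi'}$ modulo $N$, for these two vectors only.
With probability at least $1-1/X$, both $w(Q_\xi)$ and $w(Q_{\xi'})$ are $(m,\delta_0)$-good.

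\emph{Step 2: halving the degree.}
Start with $w=w(Q_\xi)$, and do the following for $j=1,\ldots,h$.
Put $k=m/2^j$, and suppose that $w$ is $(2k,\delta_{j-1})$-good.
Apply Proposition \ref{prop:step} to $w_i=x^iw$ and $\delta=\delta_j$, with new random vectors.
Its input comes from eight polynomial products.
Since $\delta_{j-1}=\delta_jX^{-6}$, property (i) shows that $\Sigma$ contains a nonzero vector.
We view it as a polynomial $\gamma_j$ with $\deg\gamma_j<2k$ and $|\gamma_j|\le X^2$, and replace $w$ with $\gamma_jw$.
By property (ii), the new $w$ is $(k,\delta_j)$-good with probability at least $1-1/X$.
All polynomials here have degree less than $n+3m<2n$.

\emph{Step 3: clearing a denominator.}
Now $w$ is $(1,X^{-3})$-good, that is, $\|qw\|\le X^{-3}$ for some integer $0<q<X$.
So each coefficient of $w$ lies within $X^{-3}$ of a fraction whose denominator divides $q$.
No other fraction with denominator less than $X$ is as close.
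This fraction is therefore the last convergent of the coefficient with denominator less than $X$, and we compute it in $\Os(K)$ bit operations.
The least common multiple $q'$ of the denominators divides $q$, and $\|q'w\|\le X^{-2}$.
Put $\gamma=q'\gamma_1\cdots\gamma_h$.
Then
\[ \deg\gamma<2m,\qquad\operatorname{ct}(\gamma)\le X^{2h+1},\qquad\|w(\gamma Q_\xi)\|\le X^{-2}.\]

\emph{Step 4: from congruences to equalities.}
Let $Q\in\Z[x]$ be the residue of $\gamma Q_\xi$ modulo $N$ with the least absolute coefficients.
Then $|Q|\le N/X^2$.
By Lemma \ref{lem:slack} (i), we have $\gamma Q_\xi\in\VV_{3m}$.
Hence $\deg Q<n+3m$, and $\mu(x^iQ)\equiv0\bmod N$ for $0\le i<n-3m$.
On the other hand,
\[ |\mu(x^iQ)|\le2n\cdot2^bN/X^2<N.\]
These integers are therefore zero, and $Q\in\VV_{3m}$.

Steps 2--4 for $\xi'$ give $\gamma'$ and $Q'$ in the same way.
By Lemma \ref{lem:slack} (i),
\[ \wn{Q}{Q'}\equiv\gamma\gamma'\wn{Q_\xi}{Q_{\xi'}}\mod N.\]
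By \eqref{eq:content}, the right side has $\operatorname{ct}<X^{4h+3}<N$.
It follows that $\wn{Q}{Q'}\ne0$.

We have used Proposition \ref{prop:step} exactly $2h+1$ times.
So the total cost is $\Os(nK)$, and the probability of failure is $o(1)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of auxiliary propositions}\label{app:aux}

\subsection{Proof of Proposition \ref{prop:window}}
We adapt the reduction of modular composition to multipoint evaluation due to Kedlaya and Umans \cite{KU}, treating the base $2^K$ as a second variable.

\begin{proof}
Write $f=x^if_1+f_0$ with $\deg f_0<i$.
We need the coefficients of $x^{-1},\ldots,x^{-t}$ in
\[ \frac{f_1\bmod c}{c}+\frac{x^{-i}f_0}{c}.\]
Only the terms of $f_0$ of degree at least $i-t$ contribute.
So, once $f_1\bmod c$ is known in $(\Z/N'\Z)[x]$, the rest costs $\Os(mL)$.
We may assume that $\deg c\ge1$.

Fix an integer $\nu\ge4$, and choose $d\asymp n^{1/\nu}$ with $d^\nu>\deg f_1$.
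Writing the exponents in base $d$, we have
\[ f_1(x)=f^*\big(x,x^d,\ldots,x^{d^{\nu-1}}\big),\]
where $f^*$ has degree less than $d$ in each variable.
Compute $x^{d^j}\bmod c$ in $(\Z/N'\Z)[x]$ for $0\le j<\nu$ by repeated squaring, at a cost of $\Os(mL)$.
Expand the coefficients in base $2^K$.
This writes the result as $g_j(x,2^K)$, where $g_j\in\Z[x,y]$ has degree $O(m)$ in each variable and coefficients of $K$ bits.

The polynomial $\Phi=f^*(g_0,\ldots,g_{\nu-1})\in\Z[x,y]$ has coefficients of $O(dK\log n)$ bits.
Its degree in each variable is less than some $\Delta=O(dm)$.
It is thus determined by $\Phi(x,x^\Delta)$, which has degree less than $\Delta^2=O(n)$.
Take a prime between $\Delta^2$ and $2\Delta^2$.
Let $\rho$ be a power of it which has $O(dK\log n)$ bits and exceeds twice our bound for the coefficients of $\Phi$.
Working modulo $\rho$, evaluate the $g_j(x,x^\Delta)$ at $x=0,\ldots,\Delta^2-1$.
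Evaluate $f^*$ at the resulting points by Theorem \ref{thm:tools} (iii), and interpolate.
This gives $\Phi$ in $\Os(ndK)$ bit operations.

Finally, $f_1\equiv\Phi(x,2^K)$ modulo $(c,N')$, and this last substitution and reduction are within the same bound.
Since $d=O(n^{1/\nu})$ and $\nu$ is arbitrary, the cost is $\Os(nK)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:small}}
In the next two lemmas, $M$ is a Hankel matrix of any order $d$ with $1\le d\le n$.
The first is a form of the classical continued fraction step.

\begin{lemma}\label{lem:schur}
Let $M$ be defined over a commutative ring $S$.
Suppose that $M_r$ is invertible, with fundamental pair $(F,G)$.
Let $M'$ be the Hankel matrix of order $d-r$ formed from the coefficients of $A'=R_F/R_G\in x^{-1}S[[x^{-1}]]$.
Then $E\tr ME=M_r\oplus M'$ for an upper unitriangular matrix $E$.
\end{lemma}

\begin{proof}
Define $\mu'$, $P'_\gamma$ and $R'_\gamma$ from $A'$ as in \S2, and put $\Phi_\gamma=\gamma F-P'_\gamma G$ for $\gamma\in S[x]$.
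If $\gamma$ is monic of degree $j$, then $\Phi_\gamma$ is monic of degree $r+j$.
Modulo polynomials, we have
\[ \Phi_\gamma A\equiv\gamma R_F-P'_\gamma R_G=R_GR'_\gamma.\]
The right side has degree less than $-r$, so $\mu(x^i\Phi_\gamma)=0$ for $i<r$.
Using $FR_G=1+GR_F$, we also get
\[ \Phi_\eta R_G=\eta+GR_GR'_\eta\qquad(\eta\in S[x]),\]
where the last term has negative degree.
Now $\mu(\Phi_\eta\Phi_\gamma)$ is the coefficient of $x^{-1}$ in $\Phi_\eta R_GR'_\gamma$.
It is therefore the coefficient of $x^{-1}$ in $\eta R'_\gamma$, which is $\mu'(\eta\gamma)$.
So the form $(f,g)\mapsto\mu(fg)$ has the matrix $M_r\oplus M'$ in the basis $1,\ldots,x^{r-1},\Phi_1,\Phi_x,\ldots,\Phi_{x^{d-r-1}}$.
\end{proof}

In the second lemma, the rule of continuing with the larger factor is taken from the directed evaluation of van der Hoeven and Lecerf \cite{HL20}.

\begin{lemma}\label{lem:split}
Let $M$ be defined over $\Z/\sigma\Z$ with $2\le\sigma\le2^L$.
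In $\Os(d\log\sigma)$ bit operations, one can compute a factorization $\sigma=\prod_i\sigma_i$ into pairwise coprime integers, numbers $r_i$, and Hankel matrices $M^{(i)}$ over $\Z/\sigma_i\Z$ with the following properties.
\begin{enumerate}
\item[(i)] For every prime $p\mid\sigma_i$, the number $r_i$ is the largest $r\le d$ with $p\nmid\det M_r$.
\item[(ii)] Over $\Z/\sigma_i\Z$, we have $E\tr ME=M_{r_i}\oplus M^{(i)}$ for an upper unitriangular matrix $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Run the algorithm of Theorem \ref{thm:tools} (i) modulo $\sigma$, with a zero test before every inversion.
Suppose that an element $a$ is tested when the current modulus is $\sigma'$.
Compute $\sigma^0=\gcd(a^e,\sigma')$ with $e=\lceil\log_2\sigma\rceil$, and put $\sigma^+=\sigma'/\sigma^0$.
These factors are coprime, and $a$ is nilpotent modulo $\sigma^0$ and a unit modulo $\sigma^+$.
Continue with the larger factor as the modulus, answering ``zero'' if it is $\sigma^0$ and ``nonzero'' otherwise.
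Set the smaller factor aside unless it is $1$.

The whole run costs $\Os(d\log\sigma)$.
Its reduction modulo any prime factor of the final modulus is a correct run over that prime field.
The factors set aside are pairwise coprime divisors of $\sigma$, each at most $\sqrt\sigma$.
Reduce $M$ modulo all of them simultaneously, and start again with each.
The recursion has depth $O(\log n)$, and each level costs $\Os(d\log\sigma)$.

This gives the $\sigma_i$ and the $r_i$.
If $r_i=0$, we take $M^{(i)}=M$.
Otherwise, Corollary \ref{cor:newton} gives the fundamental pair modulo $\sigma_i$.
Lemma \ref{lem:schur} then gives $M^{(i)}$ by two multiplications and one division of power series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
We describe a recursive procedure for a Hankel matrix $M$ of order $d$ modulo $\sigma$.
If $d=0$ or $\sigma=1$, the answer is $1$.
Otherwise, apply Lemma \ref{lem:split}.
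Reverse the order of the rows and columns of each resulting matrix, and apply the lemma again to those which are not empty.
We obtain a factorization $\sigma=\prod\sigma_i$ into pairwise coprime integers and Hankel matrices $M^{(i)}$, of orders $d_i$, such that
\[ D(M,\sigma)=\prod_iD(M^{(i)},\sigma_i).\]

We claim that $M^{(i)}\equiv0\bmod p$ for every prime $p\mid\sigma_i$.
Work modulo $p$, and let $(a'_{j+k})$ be the matrix after the first application, of order $d'$.
All its nonempty leading minors vanish.
Hence $a'_0=\cdots=a'_{d'-1}=0$, since a first nonzero $a'_j$ with $j<d'$ would give the leading minor $\pm(a'_j)^{j+1}$.
The reversed sequence $a''_j=a'_{2d'-2-j}$ thus vanishes for $j\ge d'-1$.
Let $r\ge0$ be minimal such that $a''_j=0$ for all $j\ge r$.
The reversed matrix is zero outside its leading $r\times r$ block, and this block is invertible.
So the second application splits off a block whose order equals the rank.
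This proves the claim.

For $d_i>0$, let $q_i$ be the gcd of $\sigma_i$ and the entries of $M^{(i)}$.
By the claim, every prime factor of $\sigma_i$ divides $q_i$.
The Smith form shows that
\[ D(M^{(i)},\sigma_i)=q_i^{d_i}\,D\big(M^{(i)}/q_i,\ \sigma_i/q_i\big),\]
and we compute the last factor recursively.

It remains to bound the cost for the original input.
A call of order $d$ with modulus $\sigma'$ costs $\Os(d\log\sigma')$, apart from its recursive calls.
We charge $d\,v_p(\sigma)\log p$ to each prime $p\mid\sigma'$, where $v_p$ is the $p$-adic valuation and $\sigma$ is the original modulus.
For a fixed $p$, the calls charged to $p$ form a chain.
The first has order $n$.
Each later one, of order $d$, comes with a factor $q_i^{d}$ of the answer, and $p\mid q_i$.
As the answer divides $\det M$, the sum of the later orders is at most $v_p(\det M)\le L$.
The total charge is therefore at most $(n+L)\log\sigma$.
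Multiplying the factors $q_i^{d_i}$ in a balanced tree costs $\Os(L)$, which completes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
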